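\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{Claim}{Claim}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newenvironment{subproof}{\begin{proof}[Proof of claim]\renewcommand{\qedsymbol}{$\triangle$}}{\end{proof}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}

\begin{document}

\title{Unbounded wandering domains of every order of growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\rho\in[0,\infty]$ we construct a transcendental entire function of order $\rho$ with an orbit of unbounded fast escaping wandering domains. The cases $\rho<1/2$ disprove Baker's conjecture from 1981, according to which functions of such small order have only bounded Fatou components. We also find the rate of growth at which unbounded Fatou components first appear: a summability condition of Rippon and Stallard that rules them out turns out to be sharp.
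\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a transcendental entire function, with iterates $f^n$. The \emph{Fatou set} $F(f)$ is the largest open set on which these iterates form a normal family, and its components are the \emph{Fatou components}. If $U_0$ is one of them, then $f^n(U_0)$ lies in a Fatou component $U_n$, and $(U_n)_{n\ge0}$ is the \emph{orbit} of $U_0$. When the members of the orbit are pairwise distinct, they are called \emph{wandering domains}. This paper is about how slowly $f$ can grow if it has an unbounded wandering domain. Growth is measured by the maximum modulus and the \emph{order},
\[
M_f(r)=\max_{|z|=r}|f(z)|,\qquad \rho(f)=\limsup_{r\to\infty}\frac{\log\log M_f(r)}{\log r}.
\]

The maximum modulus also limits the speed of orbits. Choose $R$ with $M_f(r)>r$ for $r\ge R$. The \emph{fast escaping set} \cite{BH,RS12} is
\[
A(f)=\{z:\text{ for some $l\geq0$, } |f^{n+l}(z)|\ge M_f^n(R)\text{ for all } n\ge0\},
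\]
and it does not depend on $R$. A Fatou component that meets $A(f)$ is contained in $A(f)$ \cite[Theorem 1.2]{RS12} and is a wandering domain \cite[Lemma 4]{BH}. Such a component is called \emph{fast escaping}. Bounded simply connected examples were found by Bergweiler \cite{Be} and Sixsmith \cite{Si}.

The first unbounded examples are due to Evdoridou, Gl\"ucksam and Pardo-Sim\'on \cite{EGP}. They constructed a function of infinite order with an orbit of unbounded fast escaping wandering domains. For each $\rho\in(1/2,1]$, they also constructed a function of order $\rho$ with one such domain, without deciding whether the rest of its orbit is unbounded. Since then, bounded simply connected wandering domains have been obtained for every order \cite{GP}, and unbounded ones with prescribed shapes, but with no bound on the growth \cite{Uc}. The following problem was left open in \cite{EGP}.

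\begin{question}[{\cite{EGP,NRS}}]
Can an entire function of order less than $1$ have an orbit of unbounded wandering domains?
\end{question}

We show that the order imposes no restriction at all.

\begin{thm}\label{thm:main}
For every $\rho\in[0,\infty]$ there is a transcendental entire function of order $\rho$ with an orbit of unbounded fast escaping wandering domains.
\end{thm}

For $\rho<1/2$, this contradicts a conjecture that goes back to Baker \cite{Ba}: if $f$ grows at most like a function of order $1/2$ and minimal type, then every Fatou component of $f$ is bounded. Zheng \cite{Zh} confirmed this for periodic and preperiodic components. For functions of order less than $1/2$, the conjecture holds when the lower order is positive \cite{Wa}, when the function is real with only real zeros \cite{NRS}, and under various other conditions on the growth \cite{HM,RS09,RS13}. It is recorded as open in the recent papers \cite{GP,BC}.

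\begin{cor}\label{cor:baker}
Baker's conjecture is false, even for functions of order zero.
\end{cor}

It is then natural to ask how strong a bound on the growth is needed to rule out unbounded Fatou components. Put $e_0=1$ and $e_{n+1}=\exp(e_n)$.

\begin{thm}\label{thm:sharp}
Let $\eps\colon[e,\infty)\to(0,\infty)$ be non-increasing, and consider the condition
\begin{equation}\label{eq:growth}
\log\log M_f(r)\le\eps(r)\log r\qquad\text{for all large } r.
\end{equation}
\begin{enumerate}[label=(\alph*)]
\item If $\sum_n\eps(e_n)<\infty$, then no transcendental entire function satisfying \eqref{eq:growth} has an unbounded Fatou component.
\item If $\sum_n\eps(e_n)=\infty$ and $\eps(e_n)\ge n^{-2}$ for large $n$, then some transcendental entire function satisfying \eqref{eq:growth} has an orbit of unbounded fast escaping wandering domains.
\end{enumerate}
\end{thm}

\begin{remark}
Part (a) is an easy consequence of a theorem of Rippon and Stallard \cite{RS13}; the new statement is (b). Some lower bound on $\eps$ is needed in (b), as $f$ is transcendental, and ours has no effect on the convergence of the series. For example, let $\log^*r$ be the least $n$ with $e_n\ge r$. Then $\eps(r)=(\log^*r)^{-c}$ allows unbounded Fatou components if and only if $c\le1$.
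\end{remark}

We do not use approximation theory: the derivative of our function is an explicit infinite product. Two ingredients come from earlier work. From Bergweiler \cite{Be}, who builds on Kisaka and Shishikura \cite{KS}, we take the idea of keeping a fast escaping orbit in the Fatou set by leading it close to critical points. From Rippon and Stallard \cite[Theorem 1.2]{RS13} we take the idea that zeros of high multiplicity can slow an orbit down slightly at each step, until it has lost a whole iterate. Their examples have real zeros, and so satisfy Baker's conjecture. Our contribution is to run the two mechanisms together on many rays, and to break the symmetry between the rays so that one orbit can overtake another. The number of rays increases in stages, in a manner reminiscent of the Anosov--Katok method \cite{AK}.

\subsection*{Notation}
We write $B(z,r)$ for the open disc with centre $z$ and radius $r$, and $X^{+\sigma}$ for the open $\sigma$-neighbourhood of a set $X\subset\C$. The constants implied by $O(\cdot)$ are absolute. The proof of a claim inside a longer proof ends with $\triangle$.

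\section{Orbits of unbounded wandering domains with controlled growth}\label{sec:main}

In this section we deduce the results of the introduction from a single construction theorem. It provides a sequence of domains that escape at essentially the maximal speed, and whose Fatou components reach arbitrarily many iterates ahead of them.

\begin{thm}\label{thm:construction}
Let $\rho\in[0,\infty]$, and let $(\delta_n)$ be a non-increasing sequence with $\sum_n\delta_n=\infty$ and $n^{-3}\le\delta_n\le1/10$ for large $n$. There are a transcendental entire function $f$, domains $T_j$ and radii $R_j\nearrow\infty$, $j\ge0$, with the following properties.
\begin{enumerate}
\item\label{it:fast} We have $M_f(r)>r$ for $r\ge R_0$, and for all $j$,
\[
f(T_j)\subset T_{j+1},\qquad T_j\subset\{|z|>R_j\},\qquad M_f(R_j)\le R_{j+1}.
\]
\item\label{it:reach} For every $\nu\ge1$ there are arbitrarily large $j$ such that $T_j$ lies in the same Fatou component as a point of modulus greater than $R_{j+\nu}$.
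\item\label{it:small} If $\rho=0$, then $\log\log M_f(r)\le3\delta_n\log r$ for all large $n$ and all $r>e_{n+1}$.
\item\label{it:order} If $\delta_n\to0$, then $\rho(f)=\rho$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:orbit}
The function $f$ in Theorem \ref{thm:construction} has an orbit $(U_j)_{j\ge0}$ of unbounded fast escaping wandering domains with $T_j\subset U_j$.
\end{cor}

\begin{proof}[Proof of Corollary \ref{cor:orbit}, using Theorem \ref{thm:construction}]
By \eqref{it:fast} and Montel's theorem, $T_j$ lies in a Fatou component $U_j$, and $f(U_j)\subset U_{j+1}$. For $z\in T_j$ we have $|f^n(z)|>R_{j+n}\ge M_f^n(R_0)$. Hence each $U_j$ meets $A(f)$, and is a fast escaping wandering domain.

If some $U_j$ is bounded, then $f(U_j)$ is open and, because $f(\partial U_j)\cap F(f)=\emptyset$, also relatively closed in $U_{j+1}$. Thus $U_{j+1}=f(U_j)$. Now suppose that $U_l$ is bounded, and choose $\nu\geq1$ with $U_l\subset B(0,R_{l+\nu})$. By induction and \eqref{it:fast}, $U_j\subset B(0,R_{j+\nu})$ for all $j\ge l$. This contradicts \eqref{it:reach}.
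\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:baker}]
Take $\delta_n=1/(10n)$ in Theorem \ref{thm:construction} and apply Corollary \ref{cor:orbit}.
\end{proof}

For Theorem \ref{thm:sharp}(a) we need the following result.

\begin{thm}[{\cite[Theorem 1.1]{RS13}, \cite[Theorem 1.5(b)]{RS12}}]\label{thm:RS}
Let $f$ be a transcendental entire function, and suppose that $M_f(r)>r$ for $r\ge R$. Put
\[
r_n=M_f^n(R),\qquad \eps_n=\max_{r_n\le r\le r_{n+1}}\frac{\log\log M_f(r)}{\log r}.
\]
If $\sum_n\eps_n<\infty$, then $f$ has no unbounded Fatou components.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
For (b), take $\rho=0$ and $\delta_n=\min\{1,\eps(e_{n+2})\}/10$ in Theorem \ref{thm:construction}. If $e_{n+1}<r\le e_{n+2}$, then $3\delta_n\le\eps(r)$. So \eqref{eq:growth} follows from property \eqref{it:small}, and Corollary \ref{cor:orbit} gives the wandering domains.

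For (a), take $R$ large in Theorem \ref{thm:RS}. It suffices to show that the sum of $\eps_n$ over the set $I=\{n:\eps_n\ge2^{-n}\}$ is finite, and we may assume that $I$ is infinite. Since $f$ is transcendental, $\log r_n\ge4^n$ for large $n$. Thus, for large $n\in I$,
\[
\log\log r_{n+2}\ge2^{-n}\log r_n\ge\sqrt{\log r_n}.
\]
List the large elements of $I$ as $n_0<n_1<\cdots$. Applying this inequality to $n_j$ and to $n_{j+2}$ gives $r_{n_{j+4}}\ge\exp(r_{n_j})$. Hence $r_{n_j}\ge e_{\lfloor j/4\rfloor+1}$, and by \eqref{eq:growth},
\[
\sum_j\eps_{n_j}\le\sum_j\eps(r_{n_j})\le4\sum_{l\ge1}\eps(e_l)<\infty.\qedhere
\]
\end{proof}

\section{Construction of the function}\label{sec:construction}

It remains to prove Theorem \ref{thm:construction}. The idea is as follows. Outside a sequence of annuli, which we call \emph{blocks}, $f$ is close to a monomial that permutes $q$ rays cyclically. In each block, $f'$ has a zero of high multiplicity on every ray. This makes $f$ almost constant on a neighbourhood of a piece of the ray, a \emph{trap}, and we place the blocks so that traps are mapped into traps.

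One \emph{marked} orbit of traps moves at essentially the maximal speed. A second orbit starts on the same ray, $q-1$ iterates ahead. The two orbits pass a given block at different times, and therefore on different rays. So a slightly asymmetric block can give the marked orbit a small advantage. We then slow down the second orbit until it has lost one whole iterate. After $q-1$ such \emph{rounds}, both orbits are in the same trap, and in Section \ref{sec:bridges} we deduce that they were in the same Fatou component from the start. Then we double $q$ and repeat.

Fix $\rho$ and $(\delta_n)$. The blocks are indexed by $n\ge N$, where $N$ is so large that $n^{-3}\le\delta_n\le1/10$ for $n\ge N$. All estimates below are valid once $N$ also exceeds an absolute constant.

\subsection{Blocks}
Block $n$ is specified by
\begin{itemize}
\item a number of rays $q_n\in\{q_{n-1},2q_{n-1}\}$;
\item a \emph{degree} $d_n>d_{n-1}$, by which we always mean an integer congruent to $1$ modulo $4q_n$;
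\item a logarithmic radius $s_n>s_{n-1}$;
\item real \emph{shifts} $\mu_{n,k}$, $k\in\Z/q_n\Z$, with $|\mu_{n,k}|\le1/4$ and $\sum_k\mu_{n,k}=0$.
\end{itemize}
We start with $q_{N-1}=q_N=4$, $d_{N-1}=2^{2^N}+1$ and $s_{N-1}=0$. Note that $m_n=d_n-d_{n-1}$ is a multiple of $2q_n$. The rays have directions $\theta_{n,k}=\theta_n+2\pi k/q_n$, where
\[
\theta_N=\frac{\pi}{2(d_{N-1}-1)},\qquad
\theta_{n+1}=\begin{cases}\theta_n,& q_{n+1}=q_n,\\[2pt] \theta_n-\dfrac{\pi}{q_n(d_n-1)},& q_{n+1}=2q_n.\end{cases}
\]
Put $s_{n,k}=s_n+\mu_{n,k}$ and $b_{n,k}=\exp(s_{n,k}+i\theta_{n,k})$, and let
\[
E_n(z)=\prod_{k}\Bigl(1-\frac z{b_{n,k}}\Bigr)^{m_n/q_n}.
\]
When the shifts vanish, $E_n(z)=(1-(z/b_{n,0})^{q_n})^{m_n/q_n}$. Our function will be
\begin{equation}\label{eq:f}
f(z)=\int_0^zG(w)\,\frac{dw}w,\qquad\text{where}\qquad G(z)=z^{d_{N-1}}\prod_{n\ge N}E_n(z).
\end{equation}

Let $c_n$ be the leading coefficient of $E_N\cdots E_n$, with $c_{N-1}=1$. Since $m_n/q_n$ is even and the shifts sum to zero, $c_n=c_{n-1}\exp(-m_n(s_n+i\theta_n))$. By induction, $\arg c_{n-1}+(d_{n-1}-1)\theta_n\equiv2\pi/q_n$ modulo $2\pi$. As $d_{n-1}\equiv1$ modulo $q_n$, it follows that
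\begin{equation}\label{eq:rotate}
c_{n-1}e^{id_{n-1}\theta_{n,k}}=|c_{n-1}|e^{i\theta_{n,k+1}}.
\end{equation}
The affine functions $\varphi_n(x)=\log|c_n|+d_nx$ satisfy
\begin{equation}\label{eq:phi}
\varphi_n(s_n)=\varphi_{n-1}(s_n)\ge s_n,\qquad \varphi_n(x)\le d_nx.
\end{equation}

Block $n$ will occupy the logarithmic radii between $\alpha_n$ and $s_n$, where
\[
\lambda_n=\frac{d_n}{d_{n-1}},\qquad \ell_n=\frac{\log\lambda_n}{q_n},\qquad \alpha_n=s_n-\ell_n,\qquad \alpha_{n,k}=\alpha_n+\mu_{n,k}.
\]
When $n$ is understood, we abbreviate $d=d_{n-1}$, $m=m_n$, $q=q_n$ and $\lambda=\lambda_n$. Our models for $G$ along ray $k$, and for the logarithmic radius of $f(b_{n,k})$, are
\[
p_{n,k}(\zeta)=e^{\varphi_{n-1}(\zeta)}\bigl(1-e^{q(\zeta-s_{n,k})}\bigr)^{m/q},\qquad
v_{n,k}=\log\int_{-\infty}^{s_{n,k}}p_{n,k}(x)\,dx.
\]
These depend only on the blocks up to $n$. The function $p_{n,k}$ is non-negative on the real line, and
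\begin{equation}\label{eq:logder}
\frac{p_{n,k}'(x)}{p_{n,k}(x)}=d\,\frac{1-e^{q(x-\alpha_{n,k})}}{1-e^{q(x-s_{n,k})}}.
\end{equation}
A change of variable gives $v_{n,k}-v_{n,k'}=d(\mu_{n,k}-\mu_{n,k'})$. When the shifts vanish we write $v_n$ for $v_{n,k}$.

\begin{lemma}\label{lem:model}
Let $P_{n,k}=p_{n,k}(\alpha_{n,k})$. For all $k$ and $k'$,
\begin{gather}
e^{\varphi_{n-1}(\alpha_{n,k})-d/q}\le P_{n,k}\le d\,e^{v_{n,k}},\label{eq:peak}\\
\varphi_{n-1}(\alpha_n-1)\le v_{n,k}\le\varphi_{n-1}(\alpha_n+1),\label{eq:value}\\
v_{n+1,k'}-v_{n,k}\ge d_n(\alpha_{n+1}-s_n-2).\label{eq:spread}
\end{gather}
\end{lemma}

\begin{proof}
We have $P_{n,k}=e^{\varphi_{n-1}(\alpha_{n,k})}(1-1/\lambda)^{m/q}$, where $m=(\lambda-1)d$ and $(1-1/\lambda)^{\lambda-1}\ge1/e$. Also $p_{n,k}(x)\ge P_{n,k}e^{d(x-\alpha_{n,k})}$ for $x\le\alpha_{n,k}$. This proves \eqref{eq:peak}. The lower bound in \eqref{eq:value} follows, because $q\ge4$, $|\mu_{n,k}|\le1/4$ and $\log d\le d/2$.

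For $x\le s_{n,k}$ we have $p_{n,k}(x)\le e^{\varphi_{n-1}(x)}$, and for $\alpha_{n,k}+1/2\le x<s_{n,k}$ the right side of \eqref{eq:logder} is at most $-d$. Hence $e^{v_{n,k}}\le2d^{-1}e^{\varphi_{n-1}(\alpha_{n,k}+1/2)}$, which gives the upper bound in \eqref{eq:value}. In particular $v_{n,k}\le\varphi_n(s_n)+d_n$. Since $v_{n+1,k'}\ge\varphi_n(\alpha_{n+1}-1)$, we obtain \eqref{eq:spread}.
\end{proof}

\subsection{Choice of the blocks}\label{sec:choice}
Call a real number $x$ \emph{remote from block $n$} if $x-s_n\ge2^n\log d_n$; we allow $n=N-1$ here. Suppose that $x$ is remote from block $n-1$, and let $A=x-s_{n-1}$. Block $n$ can then be \emph{placed at $x$} in three ways. Shifts are zero unless specified.

\begin{itemize}
\item A \emph{plain} block with parameter $\vartheta\in[0,1]$. Here $d_n$ is the least degree with $d_n\ge d^2e^{q\vartheta A}$, and $s_n$ is determined by $\alpha_n=x-2$. Unless we say otherwise, $\vartheta=0$, and then $d_n=d^2$.
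\item A \emph{guard} block. Here $s_n=x$, and $d_n$ is the least degree with $d_n\ge(1+n^{-2})d$.
\item A \emph{splitting} block with distinguished ray $\kappa$. Here $s_n=x$, $d_n$ is the least degree with $d_n\ge d+d^{4/5}$, and
\[
\mu_{n,\kappa}=(1-1/q)\,d^{-9/10},\qquad \mu_{n,k}=-d^{-9/10}/q\quad(k\ne\kappa).
\]
\end{itemize}

A \emph{round} is a finite sequence of blocks, all with the same $q$, built as follows. It begins with a splitting block $g$. Block $g+1$ is a plain block placed at the common value of $v_{g,k}$, $k\ne\kappa$. Put $n=g+1$ and $x=v_{g,\kappa}$, and carry out the following step, in which
\[
y=v_n,\qquad A=x-s_n,\qquad B=y-x,\qquad h=\frac{\delta_{n+2}A}{4q}.
\]
\begin{itemize}
\item If $B>2h$, block $n+1$ is a guard block placed at $x$. Block $n+2$ is a \emph{braking} block: $s_{n+2}=y$, and $d_{n+2}$ is the least degree for which $\ell_{n+2}\ge h$. Now repeat the step with $(n+2,v_{n+1})$ in place of $(n,x)$.
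\item If $B\le2h$, block $n+1$ is a \emph{merging} block: $s_{n+1}=y$, and $d_{n+1}$ is the least degree for which $\ell_{n+1}\ge B+2$. This ends the round.
\end{itemize}

The whole sequence of blocks is divided into \emph{stages}, with $q=4,8,16,\dots$ rays. The stage with $q$ rays consists of $q$ plain blocks and then $q-1$ rounds, each round being followed by one plain block. The last block of the stage is called \emph{terminal}, and has parameter
\[
\vartheta=\frac{\rho_q}{q-\rho_q},\qquad\text{where }\rho_q=\min\{\rho,q/2\}.
\]
Block $N$ is placed at $2^{N-1}\log d_{N-1}$. Any other block $n$ that is splitting, or lies outside the rounds, is placed at $v_{n-1}$.

We record in which block each $v_{n,k}$ is used. For a round with splitting block $g$ and merging block $g'$, set
\[
\tau(g,\kappa)=g+2,\qquad \tau(g,k)=g+1\quad(k\ne\kappa),\qquad \tau(n,k)=\min\{n+2,g'\}\quad(g<n<g').
\]
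For all other $n$, set $\tau(n,k)=n+1$. Within a stage, $\tau(n,k)$ is non-decreasing in $n$ for fixed $k$. Define
\[
\Phi(n,k)=\begin{cases}(n+1,\,2k+2),&\text{if $n$ is terminal},\\ (\tau(n,k),\,k+1),&\text{otherwise}.\end{cases}
\]
The \emph{marked orbit} is $(n_j,k_j)=\Phi^j(N,0)$, $j\ge0$. It visits every splitting block $g$, on a ray that is determined by the earlier blocks, and \emph{we take this ray as the distinguished ray $\kappa$ of block $g$}. This completes the description of the parameters.

Guard and splitting blocks are called \emph{short}, and all others \emph{long}. Put
\[
J_n=\{s_n\},\quad\sigma_n=\frac{\lambda_n-1}{100q_n}\quad(\text{$n$ short}),\qquad
J_n=[\alpha_n+2,s_n],\quad\sigma_n=\frac1{100q_n}\quad(\text{$n$ long}).
\]

\begin{lemma}\label{lem:parameters}
The construction is well defined and every round ends. For all $n\ge N$:
\begin{enumerate}
\item\label{p:size} $q_n\le n$ and $\log d_{n-1}\ge2^{(n-1)/2}$. Long blocks have $d_n\ge d^2$, and short blocks have $d+d^{4/5}\le d_n\le2d$.
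\item\label{p:gap} $\alpha_n-s_{n-1}\ge100\log d_{n-1}$.
\item\label{p:degree} $\log d_n\le\delta_n\alpha_n$, unless $n$ is terminal and $\rho>0$.
\item\label{p:terminal} Along the terminal blocks, $(\log d_n)/s_n\to\rho$ and $(\log d_{n-1})/\alpha_n\to0$.
\item\label{p:land} $v_{n,k}\in J_{\tau(n,k)}$ for all $k$. On the marked orbit, $v_{n_j,k_j}\le\alpha_{n_{j+1}}+3$.
\item\label{p:tower} $s_n\le e_n$.
\end{enumerate}
\end{lemma}

By \eqref{p:size}, any fixed positive power of $d_{n-1}$ is much larger than $2^n$, $\log d_{n-1}$ and any fixed power of $n$. We use this without further comment.

\begin{proof}
We prove \eqref{p:size}--\eqref{p:degree} by induction along the construction, checking at the same time that blocks are placed only at remote numbers. The stage with $q$ rays has more than $q$ blocks, so $q_n\le n$. Short blocks are never consecutive, so the lower bound on the degrees follows once we know that long blocks satisfy $d_n\ge d^2$.

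\emph{Blocks placed at a remote number.} Let block $n$ be placed at $x$, and let $A=x-s_{n-1}\ge2^{n-1}\log d$. Then $\alpha_n\ge x-2$, which gives \eqref{p:gap}, and \eqref{p:size} is clear. Unless the block is plain with $\vartheta>0$, we have $\log d_n\le2\log d\le2^{2-n}A\le\delta_n\alpha_n$.

Next, suppose only that $x$ is remote from block $n-1$ and that
\begin{equation}\label{eq:near}
x-3\le\alpha_n\le s_n\le x+2A.
\end{equation}
This holds for every block placed at $x$. Then $\log d_n=\log d+q\ell_n\le4qA$, and by \eqref{eq:phi} and \eqref{eq:value},
\[
v_{n,k}-s_n\ge\varphi_{n-1}(x-4)-s_n\ge d(A-4)-3A\ge2^n\log d_n.
\]
So \eqref{eq:near} implies that every $v_{n,k}$ is remote from block $n$.

\emph{Rounds.} We show that at the beginning of each step of a round,
\begin{equation}\label{eq:state}
A\ge2^n\log d_n,\qquad B\ge\log d_n.
\end{equation}
In the first step $n=g+1$, and $v_{g,\kappa}-v_{g,k}=d_{g-1}^{1/10}$ for $k\neq\kappa$. Hence $A\ge d_{g-1}^{1/10}-\log d_g$, while $B\ge d_g$ by \eqref{eq:spread}. Since $d_{g+1}=d_g^2\le4d_{g-1}^2$, this gives \eqref{eq:state}.

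Now assume \eqref{eq:state}. Then $200\log d_n\le h\le A/160$. Rounding up to a degree increases the length $\ell$ of a block by less than $1$.

If $B\le2h$, then the merging block has $x-3\le\alpha_{n+1}\le x-2$. It therefore satisfies \eqref{p:gap} and \eqref{eq:near}, with $n+1$ in place of $n$. Moreover $d_{n+1}\ge d_ne^{qB}\ge d_n^2$, and
\[
\log d_{n+1}\le\log d_n+q(2h+3)\le3qh\le\delta_{n+1}(A-3)\le\delta_{n+1}\alpha_{n+1}.
\]

If $B>2h$, then the guard block is placed at a remote number. The braking block satisfies $\alpha_{n+2}-s_{n+1}\ge h-1\ge100\log d_{n+1}$ and $d_{n+2}\ge d_{n+1}e^{qh}\ge d_{n+1}^2$, and also
\begin{equation}\label{eq:brake}
\log d_{n+2}\le\log d_{n+1}+q(h+1)\le2qh=\tfrac12\delta_{n+2}A\le\delta_{n+2}\alpha_{n+2}.
\end{equation}
In the next step, $A$ and $B$ are replaced by $A'=v_{n+1}-v_n$ and $B'=v_{n+2}-v_{n+1}$. By \eqref{eq:spread} and $\alpha_{n+1}\ge x-1$,
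\[
A'\ge d_n(A-3),\qquad B'\ge d_{n+1}(h-3).
\]
Together with \eqref{eq:brake}, this gives \eqref{eq:state} for the next step.

To see that the round ends, use \eqref{eq:value} and $\varphi_n(x)=\varphi_{n+1}(x)$ to get
\[
B'\le\varphi_{n+1}(\alpha_{n+2}+1)-\varphi_n(x-2)\le d_{n+1}(B-h+3)\le d_{n+1}(B-h/2).
\]
Both $d_{n+1}/d_n$ and $A/(A-3)$ are at most $1+n^{-2}$. Hence
\[
0<\frac{B'}{A'}\le(1+n^{-2})^2\Bigl(\frac BA-\frac{\delta_{n+2}}{8q}\Bigr).
\]
Suppose that the round never ends. As $\prod(1+n^{-2})^2$ converges and $q$ is fixed, the sum of $\delta_{n+2}$ over $n=g+1,g+3,\dots$ is then finite. This is impossible, because $(\delta_n)$ is non-increasing and not summable.

\emph{The remaining statements.} Statement \eqref{p:land} follows from the definitions, since long blocks have $\ell_n\ge(\log d)/q\ge3$, and within a round the marked orbit follows the successive numbers $x$.

For \eqref{p:terminal}, let $n$ be terminal, placed at $x=v_{n-1}$, and let $A=x-s_{n-1}$. By \eqref{p:degree}, $s_{n-1}\le2\alpha_{n-1}$. For each fixed $l$ and large $n$ we have $x\ge\varphi_{n-2}(\alpha_{n-1}-1)\ge\varphi_l(\alpha_{n-1}-1)$. Since the slope $d_l$ can be arbitrarily large, $s_{n-1}=o(A)$. Also $\log d_{n-1}\le2^{1-n}A=o(\alpha_n)$. Thus $\log d_n=(q\vartheta+o(1))A$ and $s_n=(1+\vartheta+o(1))A$. Since $q\vartheta/(1+\vartheta)=\rho_q\to\rho$, we obtain \eqref{p:terminal}.

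Finally, $s_N\le4^N\le e_N$, and $s_{n+1}\le3v_{l,k}$ for some $l\le n$ and some $k$. By \eqref{eq:phi}, \eqref{eq:value} and \eqref{p:gap}, $s_{n+1}\le3d_{n-1}(s_n+1)\le3e^{s_n/100}(s_n+1)\le e^{s_n}$. This proves \eqref{p:tower}.
\end{proof}

\subsection{Estimates for the function}
For $|z|\le e^{\alpha_l-2}$ we have
\begin{equation}\label{eq:future}
|\log E_l(z)|\le4d_{l-1}|z|e^{-\alpha_l}.
\end{equation}
Indeed, if the shifts vanish, then the left side is at most $2d_l(|z|e^{-s_l})^{q_l}=2d_{l-1}(|z|e^{-\alpha_l})^{q_l}$. For a splitting block, it is at most $2m_l|z|e^{1/4-\alpha_l}$, and $m_l\le d_{l-1}$.

By \eqref{eq:future} and Lemma \ref{lem:parameters}\eqref{p:gap}, the product in \eqref{eq:f} converges locally uniformly. So $f$ is a transcendental entire function, whose critical points are $0$ and the points $b_{n,k}$. By the Schwarz lemma, $|G(tz)|\le tM_G(|z|)$ for $0\le t\le1$, and hence
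\begin{equation}\label{eq:MG}
M_f(r)\le M_G(r).
\end{equation}

For $n\ge N-1$, let $t_n=(s_n+\alpha_{n+1})/2$, so that $t_n-s_n=\alpha_{n+1}-t_n\ge50\log d_n$. We study $f$ along ray $k$ through the entire function
\[
\Psi_{n,k}(\zeta)=e^{-i\theta_{n,k+1}}f\bigl(e^{\zeta+i\theta_{n,k}}\bigr),
\]
which depends on $n$ only through its stage. Put $\xi_n=d_{n-1}^{-1/20}$ if block $n$ is splitting, and $\xi_n=d_{n-1}^{-40}$ otherwise.

\begin{lemma}\label{lem:estimates}
The following estimates hold for $n\geq N$, and the first one also for $n=N-1$.
\begin{enumerate}
\item\label{e:circle} If $\log|z|=t_n$, then $f(z)=c_nd_n^{-1}z^{d_n}(1+O(d_n^{-40}))$.
\item\label{e:zone} If $t_{n-1}-1\le\log|z|\le t_n+1$, then $G(z)=c_{n-1}z^dE_n(z)(1+O(d^{-40}))$.
\item\label{e:sector} If $t_{n-1}-1\le\Rea\zeta\le t_n+1$ and $|\Ima\zeta|\le\pi/q$, then $\Psi_{n,k}'(\zeta)=p_{n,k}(\zeta)(1+O(\xi_n))$.
\item\label{e:ray} If $t_{n-1}\le x\le t_n$, then $\Psi_{n,k}(x)=(1+O(\xi_n))\int_{-\infty}^xp_{n,k}$.
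\item\label{e:trap} If $\zeta\in J_n^{+\sigma_n}$, then $\Psi_{n,k}(\zeta)=e^{v_{n,k}}(1+O(\xi_n))$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\log|z|\ge t_n-1$, then the zeros $b$ of $E_N\cdots E_n$, of which there are fewer than $d_n$, satisfy $|b/z|=O(d_n^{-50})$. Hence
\[
z^{d_{N-1}}E_N(z)\cdots E_n(z)=c_nz^{d_n}(1+O(d_n^{-49})).
\]
If $\log|z|\le t_n+1$, then $|z|e^{-\alpha_l}=O(d_{l-1}^{-50})$ for $l>n$, so \eqref{eq:future} gives
\[
\prod_{l>n}E_l(z)=1+O(d_n^{-48}).
\]
The first formula for $n-1$ and the second for $n$ give \eqref{e:zone}. Using both for $n$ gives $G(z)=c_nz^{d_n}(1+O(d_n^{-40}))$ when $\bigl|\log|z|-t_n\bigr|\le1$. For $\log|z|=t_n$, integrate this along the segment from $z/e$ to $z$, and note that $|f(z/e)|\le2e^{-d_n}|c_nz^{d_n}|$ by \eqref{eq:MG}. This gives \eqref{e:circle}.

If the shifts vanish, then \eqref{e:sector} follows from \eqref{e:zone} and \eqref{eq:rotate}. For a splitting block, let $z=e^{\zeta+i\theta_{n,k}}$, and slide each zero $b_{n,k'}$, $k'\ne k$, along its ray to the logarithmic radius $s_{n,k}$. This turns $E_n(z)$ into $(1-e^{q(\zeta-s_{n,k})})^{m/q}$. Each moving zero $b$ travels a logarithmic distance at most $d^{-9/10}$, and makes an angle at least $\pi/q$ with $z$. Thus $|z/(b-z)|\le1/\sin(\pi/q)\le q$, and $\log E_n(z)$ changes by at most $mqd^{-9/10}\le2qd^{-1/10}\le\xi_n$. So \eqref{e:sector} holds in this case too.

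For $x\le t_{n-1}$ we have $p_{n,k}(x)=e^{\varphi_{n-1}(x)}(1+O(d^{-40}))$. Hence \eqref{e:circle} for $n-1$ and \eqref{eq:rotate} give \eqref{e:ray} at $x=t_{n-1}$. For larger $x$, integrate \eqref{e:sector} and use $p_{n,k}\ge0$.

By \eqref{e:ray}, statement \eqref{e:trap} holds at $\zeta=s_{n,k}$. This point lies in the convex set $J_n^{+\sigma_n}$, because $|\mu_{n,k}|\le d^{-9/10}<\sigma_n$. Write $P=P_{n,k}$ and $u=e^{q(\zeta-s_{n,k})}$. By \eqref{eq:peak}, it suffices to show that
\begin{equation}\label{eq:flat}
|\Psi_{n,k}(\zeta)-\Psi_{n,k}(s_{n,k})|\le Pe^{-\sqrt d}\qquad\text{for }\zeta\in J_n^{+\sigma_n}.
\end{equation}

Suppose that the block is short. Then $q|\zeta-s_{n,k}|\le(\lambda-1)/50$ and $\lambda\le2$, so $|1-u|\le(1-1/\lambda)/20$. Also $d(\Rea\zeta-\alpha_{n,k})\le d(\ell_n+2\sigma_n)\le1.02\,m/q$. Therefore
\[
|p_{n,k}(\zeta)|\le P\,(e^{1.02}/20)^{m/q}\le Pe^{-m/q}.
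\]
Since $m/q\ge d^{4/5}/n$, integrating \eqref{e:sector} gives \eqref{eq:flat}.

Suppose that the block is long. Then $|\arg u|\le1/100$ and $|u|\le e^{1/100}$, so $|1-u|^2\le1-0.98|u|$ and $|1-u|\le e^{-0.49|u|}$. Put $X=\lambda|u|=e^{q(\Rea\zeta-\alpha_n)}$, so that $X>1000$ and $m|u|\ge0.9\,dX$. By \eqref{eq:peak},
\[
|p_{n,k}(\zeta)|\le P\exp\Bigl(\frac dq\bigl(1+\log X-0.4X\bigr)\Bigr)\le Pe^{-dX/(4q)}\le Pe^{-d(\Rea\zeta-\alpha_n)/4}.
\]
Integrate \eqref{e:sector} vertically from $\zeta$ to the real axis, and then along the axis to $s_n$. Since $\Rea\zeta-\alpha_n\ge1$ on this path, the left side of \eqref{eq:flat} is at most $4Pe^{-d/4}$.
\end{proof}

The \emph{traps} are the domains
\[
T_{n,k}=\{e^{\zeta+i\theta_{n,k}}:\zeta\in J_n^{+\sigma_n}\}.
\]
Note that $b_{n,k}\in T_{n,k}$, and that by Lemma \ref{lem:parameters}\eqref{p:size},
\begin{equation}\label{eq:sigma}
d_{n-1}^{-1/4}\le\sigma_n\le\frac1{100q_n}.
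\end{equation}

\begin{lemma}\label{lem:traps}
For all $n$ and $k$,
\begin{equation}\label{eq:land}
|\log\Psi_{n,k}(\zeta)-v_{n,k}|\le\sigma_{\tau(n,k)}/100\qquad\text{for }\zeta\in J_n^{+\sigma_n}.
\end{equation}
Moreover, $f(T_{n,k})\subset T_{\Phi(n,k)}$ and $T_{n,k}\subset F(f)$.
\end{lemma}

\begin{proof}
Let $a=\tau(n,k)$. If block $a$ is not splitting, then $\sigma_a\ge(n+2)^{-3}/100$, while $\xi_n\le d_{n-1}^{-1/20}$. If it is splitting, then block $n=a-1$ is plain with $\vartheta=0$, so $\xi_n=d_n^{-20}$, while $\sigma_a\ge d_n^{-1/4}$. In both cases \eqref{eq:land} follows from Lemma \ref{lem:estimates}\eqref{e:trap}.

Since $v_{n,k}\in J_a$, this proves the first inclusion unless $n$ is terminal. In that case block $n+1$ is long, and we use in addition that $\theta_{n,k+1}$ and $\theta_{n+1,2k+2}$ differ by $\pi/(q_n(d_n-1))<\sigma_{n+1}/2$. The traps avoid the unit disc, so they lie in $F(f)$ by Montel's theorem.
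\end{proof}

\section{Joining the traps}\label{sec:bridges}

The goal of this section is to join distant traps by paths in the Fatou set, and then to finish the proof of Theorem \ref{thm:construction}. The rays themselves need not lie in the Fatou set, since they are only approximately preserved by $f$. Instead we pull paths back, and show that they stay close to the rays.

Suppose that $n$ and $n+1$ belong to the same stage, and put
\[
I_{n,k}=[s_{n,k},s_{n+1,k}],\qquad \eta_n=d_n^{-1/3}.
\]
A \emph{bridge} over $(n,k)$ is a path from $s_{n,k}$ to $s_{n+1,k}$ that stays within distance $\eta_n$ of $I_{n,k}$ and is mapped into $F(f)$ by $\zeta\mapsto e^{\zeta+i\theta_{n,k}}$. If there is one, then $T_{n,k}$ and $T_{n+1,k}$ lie in the same Fatou component. By \eqref{eq:sigma},
\begin{equation}\label{eq:eta}
\eta_l\le\sigma_n/100\qquad\text{for }l\ge n-1.
\end{equation}

We use the following classical estimates of Bieberbach and Koebe; see \cite[Chapter 1]{Po}. If $\chi$ is univalent in $B(z,r)$, then $|\chi''(z)/\chi'(z)|\le4/r$, the image of $\chi$ contains $B(\chi(z),|\chi'(z)|r/4)$, and $|\chi(w)-\chi(z)|\le2|\chi'(z)|r$ for $|w-z|\le r/2$.

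\begin{lemma}\label{lem:bridge}
Suppose that $n$, $n+1$, $a=\tau(n,k)$ and $a'=\tau(n+1,k)$ belong to the same stage. If there is a bridge over $(l,k+1)$ for each $l$ with $a\le l<a'$, then there is a bridge over $(n,k)$.
\end{lemma}

\begin{proof}
Write $\Psi=\Psi_{n,k}=\Psi_{n+1,k}$ and $I=I_{n,k}$, and let
\[
v=v_{n,k},\qquad v'=v_{n+1,k},\qquad \sigma=\sigma_a,\qquad \sigma'=\sigma_{a'}.
\]
By Lemma \ref{lem:estimates}\eqref{e:sector} and \eqref{e:ray}, in the interior of $I$ both $\Psi$ and $\Psi'$ are non-zero, with argument $O(\xi_n+\xi_{n+1})$. Hence the curve $\Gamma(x)=\log\Psi(x)$, $x\in I$, has strictly increasing real part, and
\begin{equation}\label{eq:graph}
|\Ima\Gamma|\le\frac1{1000q},\qquad |\Ima\Gamma'|\le\frac{\Rea\Gamma'}{100}.
\end{equation}
By \eqref{eq:land}, its endpoints $w=\Gamma(s_{n,k})$ and $w'=\Gamma(s_{n+1,k})$ satisfy
\begin{equation}\label{eq:ends}
|w-v|\le\sigma/100,\qquad |w'-v'|\le\sigma'/100.
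\end{equation}

If $a=a'$, then block $a$ is merging, so $\sigma=1/(100q)$ and $[v,v']\subset J_a$. Thus $\Gamma(I)\subset J_a^{+\sigma}$, and $I$ itself is a bridge. From now on, assume that $a<a'$. Put $\beta=d_n^{-2/5}$.

\begin{Claim}\label{cl:noninj}
For $x\in I$, the function $\Psi$ is not injective in $B(x,\beta)$.
\end{Claim}

\begin{subproof}
Suppose that it is. The endpoints of $I$ are critical points of $\Psi$, so they lie outside this disc. Choose $x'=x\pm\beta/2\in I$ with $|x'-\alpha_{n+1,k}|\ge\beta/2$. Then $|\Psi''(x')/\Psi'(x')|\le8/\beta$.

Let $p=p_{n,k}$ if $x'\le t_n$, and $p=p_{n+1,k}$ otherwise. By Lemma \ref{lem:estimates}\eqref{e:sector} and Cauchy's estimate for $\log(\Psi'/p)$ in $B(x',\pi/q)$, the values of $\Psi''/\Psi'$ and $p'/p$ at $x'$ differ by at most $1$. By \eqref{eq:logder}, in the first case $p'(x')/p(x')\ge d_n$, and in the second
\[
|p'(x')/p(x')|\ge d_n\bigl|1-e^{q(x'-\alpha_{n+1,k})}\bigr|\ge d_n(1-e^{-2\beta})\ge d_n\beta.
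\]
So $d_n^{3/5}-1\le8d_n^{2/5}$, which is false.
\end{subproof}

Consider the rectangle
\[
\Omega=\{\omega:\Rea w<\Rea\omega<\Rea w',\ |\Ima\omega|<1/q\},
\]
which contains $\Gamma(I)$ apart from its endpoints.

\begin{Claim}\label{cl:branch}
There is a univalent map $\chi\colon\Omega\to\C$ with $\Psi(\chi(\omega))=e^\omega$ on $\Omega$, and $\chi(\Gamma(x))=x$ in the interior of $I$.
\end{Claim}

\begin{subproof}
Let $W$ be the image of $\Omega$ under the map $\omega\mapsto e^{\omega+i\theta_{n,k+1}}$, which is injective on $\Omega$. By Lemma \ref{lem:estimates}\eqref{e:circle} and \eqref{eq:phi}, the minimum of $|f|$ on the circle $\log|z|=t_l$ tends to infinity with $l$. So $f$ has no finite asymptotic values.

The critical values of $f$ are $0$ and the numbers
\[
f(b_{l,k'})=\exp\bigl(v_{l,k'}+i\theta_{l,k'+1}+O(\xi_l)\bigr).
\]
None of them lies in $W$. If $l\notin\{n,n+1\}$, the modulus is too small or too large, by \eqref{eq:spread}. If $l\in\{n,n+1\}$ and $k'\ne k$, the argument differs from $\theta_{n,k+1}$ by more than $1/q$. The two remaining critical values lie on $\partial W$.

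Since $W$ is simply connected, $f$ maps each component of $f^{-1}(W)$ conformally onto $W$. Take the component that contains the points $e^{x+i\theta_{n,k}}$ with $x$ in the interior of $I$. It omits $0$, because $f(0)=0$. A suitable logarithm of the corresponding inverse branch gives $\chi$.
\end{subproof}

Let $\Lambda$ be the segment from $v$ to $s_{a,k+1}$, which lies in $J_a^{+\sigma}$, followed by the bridges over $(a,k+1),\dots,(a'-1,k+1)$. The map $\omega\mapsto e^{\omega+i\theta_{n,k+1}}$ sends $\Lambda$ into $F(f)$. The path $\Lambda$ begins at $v$ and ends at $s_{a',k+1}\ge v'-\sigma'/100$. Since $v'-v>1$ by \eqref{eq:spread}, it follows from \eqref{eq:ends} that $\Lambda$ has a subpath $\Lambda_0$ that runs from the line $\Rea\omega=\Rea w+\sigma/2$ to the line $\Rea\omega=\Rea w'-\sigma'/2$ and stays between these lines. By \eqref{eq:eta}, every $\omega\in\Lambda_0$ satisfies
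\begin{equation}\label{eq:thin}
|\Ima\omega|\le\sigma/100,\qquad\text{and}\qquad|\Ima\omega|\le\sigma'/100\ \text{ if }\Rea\omega\ge\Rea w'-1.
\end{equation}
For the second bound, note that $\Rea w'-1\ge\alpha_{a'}-2>s_{a'-1}+1$, so such a point $\omega$ lies on the last bridge.

\begin{Claim}\label{cl:close}
Let $\omega\in\Lambda_0$, and let $x\in I$ be the point with $\Rea\Gamma(x)=\Rea\omega$. Then the segment from $\Gamma(x)$ to $\omega$ lies in $\Omega$, and $\chi$ maps it into $B(x,\eta_n)$.
\end{Claim}

\begin{subproof}
Let $\Delta$ be the least of the three numbers
\[
\Delta_1=\Rea\omega-\Rea w\ge\frac\sigma2,\qquad \Delta_2=\Rea w'-\Rea\omega\ge\frac{\sigma'}2,\qquad \frac1{2q}.
\]
Then $B(\Gamma(x),\Delta)\subset\Omega$. By \eqref{eq:graph}, \eqref{eq:ends} and \eqref{eq:thin}, the distance $|\omega-\Gamma(x)|$ is at most each of
\[
\frac\sigma{50}+\frac{\Delta_1}{100}\le\frac{\Delta_1}2\qquad\text{and}\qquad\frac\sigma{100}+\frac1{1000q}\le\frac1{4q}.
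\]
If $\Delta_2\le1$, it is also at most $\sigma'/50+\Delta_2/100\le\Delta_2/2$. Hence $|\omega-\Gamma(x)|\le\Delta/2$.

Now $\Psi$ is injective on $\chi(\Omega)$, which contains the disc with centre $x$ and radius $|\chi'(\Gamma(x))|\Delta/4$. By Claim \ref{cl:noninj}, this radius is less than $\beta$. So the image of the segment lies within distance $2|\chi'(\Gamma(x))|\Delta<8\beta\le\eta_n$ of $x$.
\end{subproof}

Let $\omega_-$ and $\omega_+$ be the initial and final points of $\Lambda_0$, and let $x_-,x_+\in I$ correspond to them as in Claim \ref{cl:close}. Consider the path made of the five pieces
\[
[s_{n,k},x_-],\qquad\chi([\Gamma(x_-),\omega_-]),\qquad\chi(\Lambda_0),\qquad\chi([\omega_+,\Gamma(x_+)]),\qquad[x_+,s_{n+1,k}].
\]
By Claim \ref{cl:close}, it stays within $\eta_n$ of $I$. The map $\log\Psi$ sends the middle piece to $\Lambda_0$. By \eqref{eq:graph}, \eqref{eq:ends} and \eqref{eq:thin}, it sends the first two pieces into $B(v,\sigma)\subset J_a^{+\sigma}$, and the last two into $B(v',\sigma')\subset J_{a'}^{+\sigma'}$. Since the traps lie in $F(f)$ and $f^{-1}(F(f))=F(f)$, this path is a bridge.
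\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:construction}]
Let $f$ be given by \eqref{eq:f}, with the blocks chosen in Section \ref{sec:choice}. Along the marked orbit, put
\[
T_j=T_{n_j,k_j},\qquad R_j=\exp(\alpha_{n_j}-3).
\]

\emph{Property \eqref{it:fast}.} By Lemma \ref{lem:traps}, $f(T_j)\subset T_{j+1}$. Clearly $R_j\nearrow\infty$ and $T_j\subset\{|z|>R_j\}$. The first term of the Taylor series of $f$ is $z^{d_{N-1}}/d_{N-1}$, so Cauchy's estimate gives $M_f(r)>r$ for $r\ge R_0$. Now let $n=n_j$. By \eqref{eq:MG}, Lemma \ref{lem:estimates}\eqref{e:zone}, \eqref{eq:future} and \eqref{eq:value},
\[
\log M_f(R_j)\le\varphi_{n-1}(\alpha_n-3)+4e^{-3}d+1\le v_{n_j,k_j}-d.
\]
By Lemma \ref{lem:parameters}\eqref{p:land}, this is at most $\alpha_{n_{j+1}}+3-d\le\log R_{j+1}$.

\emph{Property \eqref{it:reach}.} Consider the stage with $q$ rays. Let $l$ be its first block, and let $j_0$ be the time with $n_{j_0}=l$. We compare the marked orbit with a second orbit of $\Phi$, which at time $j_0$ is at $(l+q-1,k_{j_0})$. Within the stage, every application of $\Phi$ increases the ray index by one. So at equal times the two orbits are on the same ray, and we can write the second one as $(n_j',k_j)$.

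The second orbit reaches the first splitting block $q-1$ steps before the marked orbit does. Suppose that it reaches a splitting block $g$ exactly $\nu$ steps before the marked orbit, where $1\le\nu\le q-1$, and let $g'$ be the merging block of that round. The marked orbit arrives at $g$ on the distinguished ray $\kappa$, so the second orbit arrives on the ray $\kappa-\nu\ne\kappa$. Hence they continue through the blocks
\[
g,\ g+2,\ g+4,\ \dots,\ g'-2,\ g'\qquad\text{and}\qquad g,\ g+1,\ g+3,\ \dots,\ g'-1,\ g',
\]
respectively. The second list is longer by one, so the lead drops to $\nu-1$. It does not change between rounds. After $q-1$ rounds, the two orbits therefore arrive at the last merging block of the stage at the same time $j_1$. By the monotonicity of $\tau$, we have $n_j\le n_j'$ for $j_0\le j\le j_1$.

We show by downward induction on $j\in\{j_0,\dots,j_1\}$ that there is a bridge over $(n,k_j)$ whenever $n_j\le n<n_j'$. For $j=j_1$ there is nothing to prove. If $j<j_1$ and $n_j\le n<n_j'$, then
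\[
n_{j+1}\le\tau(n,k_j)\le\tau(n+1,k_j)\le n_{j+1}',
\]
so Lemma \ref{lem:bridge} provides the inductive step.

Taking $j=j_0$, we find that $T_{j_0}$ lies in the same Fatou component as the point $b_{l+q-1,k_{j_0}}$. As $n_{j_0+q-1}=l+q-1$, this point has modulus greater than $R_{j_0+q-1}$. Both $q$ and $j_0$ tend to infinity with the stage, so \eqref{it:reach} follows.

\emph{Property \eqref{it:small}.} Given a large $r$, choose $n$ with $t_{n-1}\le\log r\le t_n$. Then
\[
\log r\ge\alpha_n/2\ge2^{n/2},\qquad r\le\exp(s_{n+1})\le e_{n+2},
\]
by Lemma \ref{lem:parameters}. By \eqref{eq:MG} and Lemma \ref{lem:estimates}\eqref{e:zone},
\begin{equation}\label{eq:upper}
\log M_f(r)\le d_{n-1}\log r+\log M_{E_n}(r)+1\le2d_n\log r.
\end{equation}
If $\rho=0$ or $n$ is not terminal, then Lemma \ref{lem:parameters}\eqref{p:degree} and $\delta_n\ge n^{-3}$ give
\begin{equation}\label{eq:delta}
\log\log M_f(r)\le2\delta_n\log r+\log\log r+1\le3\delta_n\log r.
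\end{equation}
If $r>e_{n'+1}$, then $n\ge n'$ and so $\delta_n\le\delta_{n'}$. This proves \eqref{it:small}.

\emph{Property \eqref{it:order}.} The function $G(z)=zf'(z)$ has the same order as $f$, and has $d_n$ zeros in $B(0,e^{s_n+1})$. By Jensen's formula and Lemma \ref{lem:parameters}\eqref{p:terminal}, $\rho(f)\ge\rho$.

For the reverse inequality, assume that $\rho<\rho'<\infty$ and $\delta_n\to0$. In view of \eqref{eq:delta}, we need only consider radii with $t_{n-1}\le\log r\le t_n$, where $n$ is terminal. For large $n$ we then have $q\ge\rho'$, $d_n\le e^{\rho's_n}$ and $d_{n-1}\le r^{\rho'}$, by Lemma \ref{lem:parameters}\eqref{p:terminal}. Hence
\[
\log M_{E_n}(r)\le\frac{d_n}q\log\bigl(1+(re^{-s_n})^q\bigr)\le
\begin{cases}d_n(re^{-s_n})^q\le r^{\rho'},&r\le e^{s_n},\\ d_n\log r\le r^{\rho'}\log r,&r\ge e^{s_n}.\end{cases}
\]
The first inequality in \eqref{eq:upper} now gives $\log M_f(r)\le3r^{\rho'}\log r$. Thus $\rho(f)\le\rho'$ for every $\rho'>\rho$, and the proof is complete.
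\end{proof}

\end{document}
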